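\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}{Assumption}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\im}{\mathrm{i}}
\DeclareMathOperator{\Tr}{Tr}

\title{The Optimal Superlinear Rate of BFGS\\ with the Armijo-Wolfe Line Search}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the worst-case superlinear rate of BFGS with the Armijo-Wolfe line search on $\mu$-strongly convex functions on $\R^d$ with an $L$-Lipschitz gradient and a Lipschitz Hessian. Let $\kappa=L/\mu$, and let $C_0$ be the scaled initial suboptimality. From any starting point and any initial matrix $\mu I\preceq B_0\preceq LI$, the function gap shrinks by a factor $\exp(-\Omega(t^2/d))$ in $t$ iterations, once $t$ exceeds a constant multiple of $d\log(2\kappa)+\kappa\log(1+C_0)$. The previous global bounds have the form $(K/t)^t$, with $K$ at least linear in $C_0$. We also prove three lower bounds for $B_0=LI$. The exponent $t^2/d$ is optimal in every dimension $d\ge2$. The delay $d\log\kappa$ is necessary when $\kappa\gtrsim d^2$. The delay $\kappa\log(1+C_0)$ is necessary up to a factor $\log^2\kappa$. In particular, BFGS does not attain an accelerated linear rate.
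\end{abstract}

\section{Introduction}

We study the BFGS quasi-Newton method for the problem
\[
\min_{x\in\R^d}f(x),
\]
where $f$ is smooth and strongly convex. The classical theory shows that BFGS with a Wolfe line search converges globally and superlinearly \cite{DM74,Pow76,BN89}, but it gives no explicit superlinear rate.

Explicit rates were first obtained near the solution \cite{RN22,RN21b,JM23}. In terms of function values they have the form $(K/t)^t$, and Rodomanov and Nesterov \cite{RN21b} reached $K=O(d\log\kappa)$. Faster local rates of the form $e^{-\Omega(t^2)}$ are known for greedy, randomized and sharpened variants \cite{RN21a,LYZ22,JKRM22}, the best being of order $(1-1/d)^{\Omega(t^2)}$. These variants query the Hessian along directions other than the steps.

The work closest to ours is that of Jin, Jiang and Mokhtari \cite{JJM24}. For the Armijo-Wolfe line search they proved the global linear rate $(1-\Omega(1/\kappa))^t$ and a global rate $(K/t)^t$, with $K$ as in Table~\ref{tab}. Exact line search is treated in \cite{JJM25}. Rodomanov \cite{Rod24} obtained logarithmic dependence on the initial gap by restarting the method, with a global phase of length proportional to $\kappa^2$. Jin and Mokhtari \cite{JM25} proved an affine-invariant rate $(K/t)^t$ under strong self-concordance, with $K$ polynomial in the initial gap. Ding, Jin, Yang and Zhou \cite{DJYZ26} removed strong convexity from the linear-rate analysis and gave a matching lower bound for the smallest gradient norm. Recent counterexamples \cite{LLW26,XH26} concern ratios of nearby errors under exact line search. We know of no earlier bound that improves the order $e^{-\Theta(t\log t)}$ for classical BFGS with an inexact line search.

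\medskip\noindent\textbf{Contributions.}
We prove that unmodified BFGS converges globally at the rate $e^{-\Omega(t^2/d)}$ (Theorem~\ref{thm:main}), the order previously associated with the greedy and randomized variants. The rate also starts earlier than the known global ones. For $B_0=LI$, the term $d\kappa$ in the starting moment becomes $d\log(2\kappa)$, and $C_0$ becomes $\log(1+C_0)$. Relative accuracy $\epsilon$ is therefore reached in
\begin{equation}\label{eq:complexity}
O\Big(\kappa\log(1+C_0)+d\log(2\kappa)+\sqrt{d\log(1/\epsilon)}\Big)
\end{equation}
iterations. Theorems~\ref{thm:rate}--\ref{thm:global} show that the last term is sharp as $\epsilon\to0$, that the middle term is sharp for $\kappa\gtrsim d^2$, and that the first is sharp up to a factor $\log^2\kappa$.

\begin{table}[t]
\centering
\begin{tabular}{|c|c|c|c|}
\hline
Result & Initial matrix & Rate & Starting moment $K$\\ \hline\hline
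\cite{JJM24} & $LI$ & $(K/t)^t$ & $d\kappa+C_0\kappa$\\ \hline
\cite{JJM24} & $\mu I$ & $(K/t)^t$ & $(1+C_0)d\log\kappa+C_0\kappa$\\ \hline\hline
Corollary~\ref{cor} & $\mu I\preceq B_0\preceq LI$ & $e^{-t^2/d}$ & $d\log(2\kappa)+\kappa\log(1+C_0)$\\ \hline
Corollary~\ref{cor} & $\mu I$ & $e^{-t^2/d}$ & $d\log(2\kappa)+\min\{\kappa,1+C_0\}\log(1+C_0)$\\ \hline
\end{tabular}
\caption{Global superlinear bounds on the relative function gap. Constants that depend only on the line search parameters are omitted, also in the exponent.}\label{tab}
\end{table}

\medskip\noindent\textbf{Notation.}
We write $\|\cdot\|$ for the Euclidean and spectral norms, $\|v\|_Q=(v^\top Qv)^{1/2}$, and $H-z$ for $H-zI$. The positive constants $c,\delta,\delta_1,\delta_2$, and those hidden in $O$, $\Omega$, $\lesssim$ and $\asymp$, depend only on the line search parameters. The value of $c$ may change between statements.

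\section{Preliminaries}

\begin{assumption}\label{ass}
The function $f$ is twice differentiable, $\mu I\preceq\nabla^2f\preceq LI$ with $\mu>0$, and $\nabla^2f$ is $M$-Lipschitz with $M\ge0$.
\end{assumption}

This assumption is in force throughout. Let $x_*$ be the minimizer and $A=\nabla^2f(x_*)$. As in \cite{JJM24}, set
\[
\Delta_t=f(x_t)-f(x_*),\qquad C_t=M\mu^{-3/2}\sqrt{2\Delta_t}.
\]
A point with $f(x)\le f(x_t)$ satisfies $\|x-x_*\|\le\sqrt{2\Delta_t/\mu}$. Hence
\begin{equation}\label{eq:hess}
\|\nabla^2f(x)-A\|\le\mu C_t\qquad\text{whenever } f(x)\le f(x_t).
\end{equation}

\noindent\textbf{BFGS Update.}
Let $B_0\succ0$, $H_t=B_t^{-1}$, $g_t=\nabla f(x_t)$ and $d_t=-H_tg_t$. With $s_t=\eta_td_t$, $x_{t+1}=x_t+s_t$ and $y_t=g_{t+1}-g_t$, the update is
\[
B_{t+1}=B_t-\frac{g_tg_t^\top}{g_t^\top H_tg_t}+\frac{y_ty_t^\top}{y_t^\top s_t},\qquad
H_{t+1}=\Big(I-\frac{s_ty_t^\top}{y_t^\top s_t}\Big)H_t\Big(I-\frac{y_ts_t^\top}{y_t^\top s_t}\Big)+\frac{s_ts_t^\top}{y_t^\top s_t}.
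\]

\noindent\textbf{Armijo-Wolfe Line Search.}
Fix $0<\alpha<1/2$ and $\alpha<\beta<1$. The step size $\eta_t>0$ must satisfy
\begin{equation}\label{eq:wolfe}
f(x_{t+1})\le f(x_t)+\alpha g_t^\top s_t,\qquad g_{t+1}^\top s_t\ge\beta g_t^\top s_t .
\end{equation}
As in the superlinear analysis of \cite{JJM24}, we require $\eta_t=1$ whenever the unit step satisfies \eqref{eq:wolfe}. A \emph{run} is any sequence of iterates that obeys these rules. Runs are preserved by linear changes of variables, and $\Delta_t$ and $C_t$ are nonincreasing along them. We assume $g_t\ne0$ at the iterations under consideration, since the upper bounds are otherwise trivial.

\section{Convergence Analysis}\label{sec:analysis}

The usual potential is $\Psi(B)=\Tr B-d-\log\det B\ge0$, due to Byrd and Nocedal \cite{BN89}. Near the solution we replace it with
\[
\Phi(H)=\log\frac{\det(I+H)^2}{4^d\det H},\qquad
\Phi^\tau(H)=\log\det\big(I+\tau^{-2}(H-I)^2\big),\quad 0<\tau\le1 .
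\]
The first is twice the S-divergence \cite{Sra16} between $H$ and $I$. It grows only logarithmically at both ends of the spectrum. The second detects eigenvalues at distance more than $\tau$ from $1$. Both are nonnegative. Comparing one eigenvalue at a time gives $\Phi(H)=\Phi(H^{-1})\le\Psi(H)$ and
\begin{equation}\label{eq:basic}
1+\max\{\|H\|,\|H^{-1}\|\}\le4e^{\Phi(H)},\qquad \Phi^\tau(H)\le2\Phi(H)+d\log(16/\tau^2).
\end{equation}
On quadratics, the monotonicity of such spectral potentials goes back to Fletcher's eigenvalue property \cite{Fle70}. A log-determinant potential is also the source of the factor $\log\kappa$ in \cite{RN21b}.

A tilde denotes a quantity expressed in the variable $A^{1/2}x$. Thus $\tilde B_t=A^{-1/2}B_tA^{-1/2}$, $\tilde H_t=\tilde B_t^{-1}$, $\tilde g_t=A^{-1/2}g_t$ and $\tilde d_t=A^{1/2}d_t$. Write $\Phi_t=\Phi(\tilde H_t)$, $\Phi_t^\tau=\Phi^\tau(\tilde H_t)$, $u_t=\tilde d_t/\|\tilde d_t\|$, and
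\begin{gather*}
\rho_t=u_t^\top\tilde B_tu_t,\qquad \zeta_t=\tilde g_t^\top(I+\tilde B_t)^{-1}\tilde g_t,\\
\ell_t=\log\frac{\rho_t}{4\big(u_t^\top(I+\tilde H_t)^{-1}u_t\big)^2},\qquad
\ell^\tau_t=-2\log\big|\tau\,u_t^\top(\tilde H_t-1-\im\tau)^{-1}u_t\big| .
\end{gather*}

\subsection{Intermediate Results}

The numbers $\ell_t$ and $\ell_t^\tau$ are the amounts by which the two potentials would fall if $f$ were quadratic.

\begin{lemma}\label{lem:pot}
We have $\ell_t,\ell_t^\tau\ge0$. If $C_t\le1/2$, then
\[
\Phi_{t+1}\le\Phi_t-\ell_t+34C_t,\qquad \Phi^\tau_{t+1}\le\Phi^\tau_t-\ell^\tau_t+50C_t/\tau .
\]
\end{lemma}

We measure progress by $\zeta_t$, which is controlled in every step, whatever the size of $B_t$.

\begin{lemma}\label{lem:one}
There is $\delta_1\le1/2$ such that the following hold whenever $C_t\le\delta_1$.
\begin{itemize}
\item[(a)] If $\ell_t\le\delta_1$, then $\eta_t=1$, $\rho_t\in[1/2,2]$ and $|\rho_t-1|\lesssim\sqrt{\ell_t}$.
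\item[(b)] $\zeta_{t+1}\lesssim(\ell_t+C_t)e^{2\ell_t}\zeta_t$.
\item[(c)] $\zeta_t\le9\Delta_t$ and $\Delta_t\le4e^{\Phi_t}\zeta_t$.
\end{itemize}
\end{lemma}

The next lemma is the key to the new rate. A single step can be slow at scale $\tau$ and still leave $\Phi^\tau$ almost unchanged. In that case, however, the next direction is aligned with the error of the matrix, and the next step reduces a potential.

\begin{lemma}\label{lem:two}
There is $\delta_2\le\delta_1$ with the following property. Let $0<\tau\le\delta_2$ and $X\ge\max\{\|\tilde H_t\|,\|\tilde B_t\|\}$. If $C_t\le\delta_2\tau^2X^{-3}$ and $\ell_j+\ell_j^\tau\le\delta_2$ for both $j=t$ and $j=t+1$, then $\zeta_{t+1}\lesssim\tau^2\zeta_t$.
\end{lemma}

\section{Global Linear Convergence Rates}\label{sec:linear}

Call $(P,\kappa_P)$ a \emph{weight} if $P\succ0$ and $P/\kappa_P\preceq\nabla^2f(x)\preceq P$ whenever $f(x)\le f(x_0)$. The pair $(LI,\kappa)$ is a weight, and by \eqref{eq:hess} so is $(A+\mu C_0I,\,1+2C_0)$. The following estimate comes from the argument for the linear rate in \cite{JJM24}. We keep the final value of the potential instead of discarding it, so that it also controls the matrix.

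\begin{proposition}\label{prop:linear}
Let $(P,\kappa_P)$ be a weight and $\Psi_t=\Psi(P^{-1/2}B_tP^{-1/2})$. For all $t\ge0$,
\[
t+\Psi_t\le\Psi_0+\frac{\kappa_P}{2\alpha(1-\beta)}\sum_{j<t}\Big(1-\frac{\Delta_{j+1}}{\Delta_j}\Big),
\qquad \Phi_t\le\Psi_t+d\log\kappa_P .
\]
\end{proposition}

\section{Condition Number Independent Convergence Rates}\label{sec:indep}

Once $C_t$ falls below a constant, the earlier iterations matter only through $\Phi_t$. This is why no restart is needed.

\begin{proposition}\label{prop:local}
There is $\delta\le\delta_1$ with the following property. Suppose $C_{t_0}\le\delta$, and put $S=35(\Phi_{t_0}+1)$. Then:
\begin{itemize}
\item[(a)] $\Phi_t+\sum_{t_0\le j<t}\ell_j\le S$ for all $t\ge t_0$, and $\eta_t\ne1$ for at most $S/\delta_1$ indices $t\ge t_0$;
\item[(b)] $C_{t_0+n}\le e^{-n}$ for all $n\ge S/\delta$;
\item[(c)] $\Delta_{t_0+n}\le(O(S)/n)^n\Delta_{t_0}$ for all $n\ge1$.
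\end{itemize}
\end{proposition}

\section{Global Superlinear Convergence Rates}\label{sec:super}

By \eqref{eq:basic}, the potential $\Phi^\tau$ can pay for only $O(S+d\log(1/\tau))$ steps that violate the hypothesis of Lemma~\ref{lem:two}. Over $n$ steps we can therefore take $\tau=e^{-\Omega(n/d)}$ and still gain a factor $\tau^2$ in half of them.

\begin{proposition}\label{prop:fast}
There is $c>0$ such that, if $C_{t_0}\le\delta$, then $\Delta_{t_0+n}\le e^{-cn^2/d}\Delta_{t_0}$ for all $n\ge(d+\Phi_{t_0})/c$.
\end{proposition}

Together with Proposition~\ref{prop:linear}, this yields our main result.

\begin{theorem}\label{thm:main}
There is $c>0$, depending only on $\alpha$ and $\beta$, with the following property. Suppose Assumption~\ref{ass} holds. Consider any run from any $x_0\in\R^d$ and $B_0\succ0$, let $(P,\kappa_P)$ be a weight, and put
\[
K=\Psi(P^{-1/2}B_0P^{-1/2})+d\log(2\kappa_P)+\kappa_P\log(1+C_0).
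\]
Then all but $O(K)$ steps are unit steps, and
\[
\frac{f(x_t)-f(x_*)}{f(x_0)-f(x_*)}\le\exp\Big(-\frac{c\,t^2}{d}\Big)\qquad\text{for all }t\ge K/c .
\]
If $C_0\le\delta$, the same holds with $K=d+\Phi(\tilde B_0)$.
\end{theorem}

\begin{corollary}\label{cor}
If $\mu I\preceq B_0\preceq LI$, the conclusions hold with $K=d\log(2\kappa)+\kappa\log(1+C_0)$. The last term can be omitted when $C_0\le\delta$. If $B_0=\mu I$, it can be replaced by $\min\{\kappa,1+C_0\}\log(1+C_0)$.
\end{corollary}

\section{Complexity Analysis}\label{sec:complexity}

\noindent\textbf{Upper bound.}
For $\mu I\preceq B_0\preceq LI$, Corollary~\ref{cor} gives $\Delta_t\le\epsilon\Delta_0$ after the number of iterations in \eqref{eq:complexity}. As $\epsilon\to0$, a rate $(K/t)^t$ gives only $O(\log(1/\epsilon)/\log\log(1/\epsilon))$.

\medskip\noindent\textbf{Lower bounds.}
The next three theorems hold for all admissible $\alpha,\beta$. In each, $f$ satisfies Assumption~\ref{ass} with $L/\mu=\kappa$, and the run starts from $B_0=LI$.

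\begin{theorem}[The exponent]\label{thm:rate}
For every $d\ge2$ and $\kappa>1$, there are a quadratic $f$ and a run consisting of unit steps such that
\[
\lim_{t\to\infty}\frac{\log\Delta_t}{t^2}\ge-\frac{\log(9/4)}{d-1}.
\]
In particular, $\Delta_t\ge e^{-2t^2/d}\Delta_0$ for all large $t$.
\end{theorem}

Thus the worst-case rate is $e^{-\Theta(t^2/d)}$, for every line search that tests the unit step first.

\begin{theorem}[The term $d\log\kappa$]\label{thm:delay}
There is $c>0$ such that, for every $d\ge2$ and $\kappa\ge d^2/c$, there are a quadratic $f$, a run, and a time $T\ge c\,d\log\kappa$ with $\Delta_T\ge e^{-T/c}\Delta_0$.
\end{theorem}

So no bound of the form $(K/t)^t$ or $e^{-\Omega(t^2/d)}$ can start after $o(d\log\kappa)$ iterations, even when $C_0=0$. Powell \cite{Pow86} found a transient of logarithmic length for unit steps in two variables. Our construction produces such a transient once for each dimension.

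\begin{theorem}[The term $\kappa\log(1+C_0)$]\label{thm:global}
There is $c>0$ such that, for every $\kappa\ge1/c$, there is a dimension $d\le\kappa/\log^2\kappa$ with the following property. For every sufficiently large $T$, there are a function $f$ on $\R^d$ and a run with
\[
\log\frac{\Delta_0}{\Delta_T}\le\frac{T\log^2\kappa}{c\,\kappa}
\qquad\text{and}\qquad
\log(1+C_0)\le\frac{T\log^2\kappa}{c\,\kappa}.
\]
\end{theorem}

The first inequality shows that the linear rate $1-\Omega(1/\kappa)$ of \cite{JJM24} is optimal up to a factor $\log^2\kappa$. Since $d$ does not grow with $T$, the two inequalities together show that the coefficient $\kappa$ of $\log(1+C_0)$ in Corollary~\ref{cor} cannot be replaced by $o(\kappa/\log^2\kappa)$.

\section{Conclusions, Limitations, and Future Directions}

BFGS with the Armijo-Wolfe line search has worst-case rate $e^{-\Theta(t^2/d)}$, and this rate starts after $O(d\log(2\kappa)+\kappa\log(1+C_0))$ iterations. The constants in the upper bound are not optimized. The three lower bounds use different instances and do not cover all parameter ranges. Theorem~\ref{thm:rate} is asymptotic in $t$. Theorem~\ref{thm:delay} needs $\kappa\gtrsim d^2$. Theorem~\ref{thm:global} loses a factor $\log^2\kappa$ and uses a large $C_0$ and a dimension that grows with $\kappa$. The last two also use the freedom to choose a Wolfe step after the unit step is rejected. The exact length of the global phase in fixed dimension remains open.

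\appendix

\section{Proofs in Section~\ref{sec:analysis}}

We work in the variable $A^{1/2}x$, drop the tildes and the index $t$, and write $+$ for $t+1$. By \eqref{eq:hess},
\begin{equation}\label{eq:hess2}
\|\nabla^2f(x)-I\|\le C_t\ \text{ whenever } f(x)\le f(x_t),\qquad\text{and so}\qquad \|y-s\|\le C_t\|s\| .
\end{equation}
Put $\Pi=I-uu^\top$, $H^\circ=\Pi H\Pi+uu^\top$ and $m=u^\top(I+H)^{-1}u$. The matrix $H^\circ$ is the BFGS update for $y=s$.

\subsection{Proof of Lemma~\ref{lem:pot}}

Cramer's rule, in an orthonormal basis containing $u$, gives
\[
\det(H^\circ-z)=(1-z)\det(H-z)\;u^\top(H-z)^{-1}u .
\]
Also $\Phi^\tau(H)=2\log|\det(H-1-\im\tau)|-2d\log\tau$. Taking $z=0,-1,1+\im\tau$, we obtain
\[
\Phi(H^\circ)=\Phi(H)-\ell,\qquad \Phi^\tau(H^\circ)=\Phi^\tau(H)-\ell^\tau .
\]
We have $\ell^\tau\ge0$ because $\|(H-1-\im\tau)^{-1}\|\le1/\tau$. Jensen's inequality gives $m=u^\top B(I+B)^{-1}u\le\rho/(1+\rho)$, so
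\begin{equation}\label{eq:jensen}
e^\ell=\frac{\rho}{4m^2}\ge\frac{(1+\rho)^2}{4\rho}\ge1,\qquad\text{and in particular}\quad 1+\rho\le4e^\ell .
\end{equation}

Now let $C_t\le1/2$. Put $\bar y=y/\|s\|$ and $a=u^\top\bar y$, so that $|a-1|\le C_t$ and $|\log a|\le2C_t$. Define
\[
w=-\Pi\bar y/a+(a^{-1/2}-1)u,\qquad U=I+uw^\top .
\]
Then $U\Pi=I-u\bar y^\top/a$ and $Uu=a^{-1/2}u$. Therefore
\begin{equation}\label{eq:congr}
H_+=UH^\circ U^\top,\qquad \det U=a^{-1/2},\qquad \|w\|\le3C_t .
\end{equation}
Since $U^{-1}=I-a^{1/2}uw^\top$, the matrix $Z=U^{-1}U^{-\top}-I$ has nuclear norm $\|Z\|_*\le16C_t$. Using $|\det(I+Y)|\le e^{\|Y\|_*}$, we get
\[
|\det(H_+-z)|=a^{-1}|\det(H^\circ-z-zZ)|\le a^{-1}|\det(H^\circ-z)|\exp\big(16C_t|z|\,\|(H^\circ-z)^{-1}\|\big).
\]
With $z=-1$ and $\det H_+=\det H^\circ/a$, this gives $\Phi(H_+)\le\Phi(H^\circ)+34C_t$. With $z=1+\im\tau$, it gives $\Phi^\tau(H_+)\le\Phi^\tau(H^\circ)+4C_t+32\sqrt2\,C_t/\tau$. \qed

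\subsection{Proof of Lemma~\ref{lem:one}}

(a) Let $\phi(\eta)=f(x_t+\eta d_t)/\|d_t\|^2$, so that $\phi'(0)=-\rho$. Let $\bar\eta>0$ solve $\phi(\bar\eta)=\phi(0)$. By \eqref{eq:hess2}, $|\phi''-1|\le C_t$ on $[0,\bar\eta]$. Hence $2\rho/(1+C_t)\le\bar\eta\le4\rho$, and every Wolfe step has $\eta\le4\rho$.

By \eqref{eq:jensen}, $(\rho-1)^2\le4\rho(e^\ell-1)\lesssim\ell$ when $\ell\le1$. For small $\delta_1$ we thus have $\rho\in[1/2,2]$, $\bar\eta>1$, and
\[
\phi(1)-\phi(0)\le-\rho+\tfrac12(1+C_t)\le-\alpha\rho,\qquad \phi'(1)\ge-\rho+1-C_t\ge-\beta\rho .
\]
So the unit step is accepted.

(b) Let $G=I+B$. From $g=-\|d_t\|Bu$ we get $g^\top Hg=\rho\|d_t\|^2$ and
\begin{equation}\label{eq:zeta}
\zeta=(\rho-m)\|d_t\|^2\ge\frac{\rho^2}{1+\rho}\|d_t\|^2 .
\end{equation}
Since $gg^\top\preceq\zeta G$, we have $I+B_+\succeq(1-\zeta/g^\top Hg)G=(m/\rho)G$. Moreover $\rho/m=4me^\ell\le4e^\ell$. Thus
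\[
\zeta_+\le4e^\ell\|g_+\|_{G^{-1}}^2 .
\]
In every step, $\|y\|\le\frac32\eta\|d_t\|\le6\rho\|d_t\|\le12e^{\ell/2}\sqrt\zeta$, by \eqref{eq:jensen} and \eqref{eq:zeta}. Hence $\zeta_+\le676e^{2\ell}\zeta$, which proves (b) when $\ell>\delta_1$.

If $\ell\le\delta_1$, then $\eta=1$, $\|d_t\|^2\le6\zeta$ and $g_+=-\|d_t\|(B-I)u+(y-s)$. By \eqref{eq:jensen},
\[
\|(B-I)u\|_{G^{-1}}^2=\rho+1-4m\le2\sqrt\rho\,(e^{\ell/2}-e^{-\ell/2})\lesssim\ell .
\]
With \eqref{eq:hess2}, this gives $\zeta_+\lesssim(\ell+C_t^2)\zeta$.

(c) By \eqref{eq:hess2}, $\|g\|^2/9\le\Delta_t\le\|g\|^2$. By \eqref{eq:basic}, $\zeta\le\|g\|^2\le4e^{\Phi_t}\zeta$. \qed

\subsection{Proof of Lemma~\ref{lem:two}}

By Lemma~\ref{lem:one}(a), $\eta=1$ and $\rho,\rho_+\in[1/2,2]$. Rescale so that $d_t=u$. Put $v=d_{t+1}$, $r=\|v\|$ and $z=1+\im\tau$. With respect to $\R u\oplus u^\perp$, write
\[
H=\begin{pmatrix}h&k^\top\\k&Q\end{pmatrix},\qquad H^\circ=\begin{pmatrix}1&0\\0&Q\end{pmatrix}.
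\]
The block inverse formula gives $1/\rho=h-k^\top Q^{-1}k$, and
\[
\gamma:=(B-I)u=(\rho-1)u-\rho Q^{-1}k,\qquad v^\circ:=H^\circ\gamma=(\rho-1)u-\rho k .
\]

\emph{The nonquadratic error.}
We have $\|g_++\gamma\|\le C_t$ and $\|\gamma\|,\|H^\circ\|\le X$. By \eqref{eq:congr}, $\|H_+-H^\circ\|\le11C_tX$. Recall that $v=-H_+g_+$, and that both resolvents at $z$ have norm at most $1/\tau$. It follows that the three left-hand sides below are $O(C_tX^2)$, $O(C_tX^3)$ and $O(C_tX^3/\tau)$. For small $\delta_2$, therefore,
\begin{equation}\label{eq:errors}
\|v-v^\circ\|\le\tau,\quad |v^\top B_+v-\gamma^\top H^\circ\gamma|\le\tau^2,\quad
\tau\|(H_+-z)^{-1}v-(H^\circ-z)^{-1}v^\circ\|\le\tau .
\end{equation}
Since $\gamma^\top H^\circ\gamma=(\rho-1)^2+\rho^2k^\top Q^{-1}k$ and $v^\top B_+v=\rho_+r^2$, the first two bounds give
\begin{equation}\label{eq:k}
\rho\|k\|\le r+\tau,\qquad \rho^2k^\top Q^{-1}k\le2r^2+\tau^2 .
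\end{equation}

\emph{Step $t$.}
Let $F=1/(u^\top(H-z)^{-1}u)=h-z-k^\top(Q-z)^{-1}k$. Then $|F|=\tau e^{\ell^\tau/2}$ and $-\operatorname{Im}F=\tau(1+\|(Q-z)^{-1}k\|^2)$. Hence
\[
\|(Q-z)^{-1}k\|^2\le e^{\delta_2/2}-1\le\delta_2,\qquad |h-1|\le3\tau+\sqrt{\delta_2}\,\|k\| .
\]
We have $\rho-1=\rho(1-h)+\rho k^\top Q^{-1}k$, so \eqref{eq:k} yields
\begin{equation}\label{eq:first}
|\rho-1|\le9\tau+(\sqrt{\delta_2}+4r)r .
\end{equation}

\emph{Step $t+1$.}
By the definition of $\ell_+^\tau$, the Cauchy--Schwarz inequality and \eqref{eq:errors},
\begin{equation}\label{eq:second}
\frac r2\le e^{-\ell^\tau_+/2}r\le\tau\|(H_+-z)^{-1}v\|\le|\rho-1|+\rho\tau\|(Q-z)^{-1}k\|+\tau\le|\rho-1|+3\tau .
\end{equation}

Lemma~\ref{lem:one}(a) and \eqref{eq:second} show that $r\lesssim\sqrt{\delta_2}$. So $2\sqrt{\delta_2}+8r\le1/2$ for small $\delta_2$. Substituting \eqref{eq:first} into \eqref{eq:second} then gives $r\le48\tau$. Finally, $\zeta_+\le\rho_+r^2\le2r^2$, while $\zeta\ge1/6$ by \eqref{eq:zeta}. \qed

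\section{Proofs in Sections~\ref{sec:linear}--\ref{sec:super}}

\subsection{Proof of Proposition~\ref{prop:linear}}

Put $\xi=g_t^\top H_tg_t$, $Y=g_t^\top P^{-1}g_t/\xi$ and $\pi=1-\Delta_{t+1}/\Delta_t$. The standard identity $\det B_{t+1}/\det B_t=y_t^\top s_t/s_t^\top B_ts_t$ gives
\[
\Psi_{t+1}-\Psi_t=\frac{y_t^\top P^{-1}y_t}{y_t^\top s_t}-Y+\log\frac{s_t^\top B_ts_t}{y_t^\top s_t}.
\]
The sublevel set is convex, so $y_t=Js_t$ with $0\prec J\preceq P$, and the first term is at most $1$. Strong convexity on that set gives $g_t^\top P^{-1}g_t\ge2\Delta_t/\kappa_P$. Hence \eqref{eq:wolfe} implies
\[
\frac{s_t^\top B_ts_t}{y_t^\top s_t}\le\frac{\eta_t}{1-\beta},\qquad \pi\ge\frac{\alpha\eta_t\xi}{\Delta_t}\ge\frac{2\alpha\eta_t}{\kappa_PY}.
\]
With $\kappa'=\kappa_P/(2\alpha(1-\beta))$, we obtain
\[
\Psi_{t+1}-\Psi_t\le1-Y+\log Y+\log(\kappa'\pi)\le\kappa'\pi-1 .
\]
Summing proves the first claim. For the second, write
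\[
\Phi_t=2\log\det\tfrac12(A+B_t)-\log\det A-\log\det B_t ,
\]
and use $P/\kappa_P\preceq A\preceq P$ together with $2\log\frac{1+x}2\le x-1$. \qed

\subsection{Proof of Proposition~\ref{prop:local}}

Shift the indices so that $t_0=0$, and put $S_n=\Phi_0+34\sum_{j<n}C_j$. Lemma~\ref{lem:pot} gives $\Phi_n+\sum_{j<n}\ell_j\le S_n$. By Lemma~\ref{lem:one}(b), (c) and the AM-GM inequality, there is $c_1\ge1$, independent of $\delta$, such that
\begin{equation}\label{eq:amgm}
\Delta_n/\Delta_0\le36e^{2S_n}(c_1S_n/n)^n\qquad(n\ge1).
\end{equation}
If $n\ge\max\{1,\Phi_0/\delta\}$, then $S_n\le35\delta n$. Choose $\delta\le\min\{\delta_1,1/6\}$ with $35c_1\delta e^{70\delta}\le e^{-2}$. For such $n$, \eqref{eq:amgm} gives $\Delta_n\le36e^{-2n}\Delta_0$, and so $C_n\le6\delta e^{-n}$. This proves (b).

It also gives $\sum_jC_j\le\Phi_0+5\delta$, so $S_n\le S$ for all $n$. Part (a) follows, using Lemma~\ref{lem:one}(a) for the step sizes. Part (c) follows from \eqref{eq:amgm} when $n\ge S$, and from monotonicity when $n<S$. \qed

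\subsection{Proof of Proposition~\ref{prop:fast}}

Again take $t_0=0$. Let $n$ exceed a sufficiently large constant multiple of $d+S$, and set
\[
\tau=\exp\Big(-\frac{\delta_2n}{16d}\Big),\qquad X=4e^S .
\]
Then $\tau\le\delta_2$. By Proposition~\ref{prop:local} and \eqref{eq:basic}, every $t\ge n$ satisfies $\|\tilde H_t\|,\|\tilde B_t\|\le X$ and $C_t\le e^{-t}\le\delta_2\tau^2X^{-3}$. Lemma~\ref{lem:pot} and \eqref{eq:basic} give
\[
\sum_{t=n}^{2n}(\ell_t+\ell_t^\tau)\le S+\Phi_n^\tau+\frac{100e^{-n}}\tau
\le3S+d\log16+\frac{\delta_2n}8+100\le\frac{\delta_2n}4 .
\]
Thus at most $n/4$ of these indices have $\ell_t+\ell^\tau_t>\delta_2$. Lemma~\ref{lem:two} therefore applies to at least $n/2$ indices in $[n,2n)$. At the others, Lemma~\ref{lem:one}(b) gives $\zeta_{t+1}\lesssim e^{3\ell_t}\zeta_t$. By Lemma~\ref{lem:one}(c),
\[
\frac{\Delta_{2n}}{\Delta_n}\le36\,e^{4S+O(n)}\tau^n\le\exp\Big(-\frac{\delta_2n^2}{32d}\Big).
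\]
Since $\Delta_t$ is nonincreasing, this proves the proposition. \qed

\subsection{Proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor}}

Proposition~\ref{prop:linear} and the inequality $1-x\le\log(1/x)$ show that $\Delta_t\to0$. Let $t_0$ be the first index with $C_{t_0}\le\delta$. If $t_0\ge1$, then $C_0\ge C_{t_0-1}>\delta$, and
\[
\sum_{j<t_0}\Big(1-\frac{\Delta_{j+1}}{\Delta_j}\Big)\le1+\log\frac{\Delta_0}{\Delta_{t_0-1}}\le1+2\log\frac{C_0}\delta\lesssim\log(1+C_0).
\]
Hence Proposition~\ref{prop:linear} gives $t_0+d+\Phi_{t_0}\lesssim K$ in all cases. The theorem now follows from Propositions~\ref{prop:local}(a) and~\ref{prop:fast}, since $t-t_0\ge t/2$ for $t\ge2t_0$. If $C_0\le\delta$, apply these propositions with $t_0=0$.

For the corollary, take $P=LI$. Then $\Psi(B_0/L)\le d\log\kappa$ and $\Phi(\tilde B_0)\le d\log\kappa$. If $B_0=\mu I$ and $1+2C_0\le\kappa$, take $P=A+\mu C_0I$ instead. The eigenvalues of $P^{-1}B_0$ then lie in $[1/(2\kappa),1]$, so $\Psi_0\le d\log(2\kappa)$. \qed

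\section{Proofs in Section~\ref{sec:complexity}}

For Theorems~\ref{thm:rate} and~\ref{thm:delay}, it suffices to find a run on $\frac12\|x\|^2$ with $I\preceq B_0\preceq\kappa I$. In the variable $(B_0/L)^{1/2}x$, the initial matrix is $LI$ and the Hessian has its spectrum in $[L/\kappa,L]$.

\subsection{Proof of Theorem~\ref{thm:rate}}

A unit step on $\frac12\|x\|^2$ reads
\begin{equation}\label{eq:quad}
x_{t+1}=(I-H_t)x_t,\qquad I-H_{t+1}=\Pi_t(I-H_t)\Pi_t,
\end{equation}
where $\Pi_t$ is the orthogonal projector onto $(H_tx_t)^\perp$. We find a self-similar solution in the limit $H_t\to I$, and then perturb it. Put $n=d-1$.

\medskip\noindent\emph{Step 1: a polynomial identity.}
We use Stieltjes' variational method for the zeros of polynomials; see \cite[Section 6.8]{Sze75}. For $q\in(0,1)$ and $x\ge\log(1/q)$, let
\[
G(x)=\int_{\log(1/q)}^x\log\frac{e^\theta-q}{qe^\theta-1}\,d\theta .
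\]
This function is finite and concave, with slope $+\infty$ at the left endpoint. Consider
\[
\sum_{i=1}^n\theta_i^2-\sum_{i<j}G(\theta_j-\theta_i)\qquad\text{on the set }\{\theta_{i+1}-\theta_i\ge\log(1/q)\text{ for all } i<n\}.
\]
It is strongly convex. Its unique minimizer is interior because of the infinite slope, and depends continuously on $q$ by the implicit function theorem. With $\lambda_i=e^{\theta_i}$, interiority and stationarity say that
\[
0<q\lambda_1<\lambda_1<q\lambda_2<\dots<q\lambda_n<\lambda_n,\qquad
\lambda_i^2=\prod_{j\ne i}\frac{\lambda_i-q\lambda_j}{q\lambda_i-\lambda_j}.
\]
Let $p(z)=\prod_i(z-\lambda_i)$. The last equations state that $z^2q^{-n}p(qz)+p(z/q)$ vanishes at each $\lambda_i$. Comparing the constant term and the two leading coefficients gives
\begin{equation}\label{eq:poly}
z^2q^{-n}p(qz)+p(z/q)=(z^2-\Lambda z+1)p(z),\qquad \Lambda=(1/q-1)\sum_i\lambda_i .
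\end{equation}
At $z=-1$ this becomes
\[
2+\Lambda=q^{-n}\prod_i\frac{q+\lambda_i}{1+\lambda_i}+\prod_i\frac{1/q+\lambda_i}{1+\lambda_i}.
\]
Each summand is at most $q^{-n}$. Their product is at least $q^{-n}$, because $(q+\lambda)(1/q+\lambda)\ge(1+\lambda)^2$. So $2q^{-n/2}\le2+\Lambda\le2q^{-n}$. By continuity, we can fix $q$ with $q^n\in[4/9,2/3]$ and $\Lambda=1$.

\medskip\noindent\emph{Step 2: the self-similar solution.}
By interlacing, $m(z)=q^np(z/q)/(zp(z))$ has $d$ positive residues, and they sum to one. Hence $m(z)=u^\top(z-E)^{-1}u$ for $E=\operatorname{diag}(0,\lambda_1,\dots,\lambda_n)$ and a unit vector $u$ with no zero entry. Expanding at infinity gives $u^\top Eu=(1-q)\sum_i\lambda_i=q$.

Let $\Pi=I-uu^\top$, $E_+=\Pi E\Pi$ and $k=\Pi Eu$. The Schur complement formula gives $1/m(z)=z-q-k^\top(z-E_+)^{-1}k$. Using \eqref{eq:poly} at the point $z/q$, we find
\[
(Eu)^\top(z-E_+)^{-1}Eu=\frac{q^2}z+z-q-\frac1{m(z)}=q^{1-n}m(z/q)=q^{2-n}u^\top(z-qE)^{-1}u .
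\]
The right side has $d$ distinct poles. Thus $E_+$ and $qE$ have the same simple spectrum, and the spectral weights of $Eu$ and $q^{1-n/2}u$ agree. Setting $E_*=q^{n/2-1}E$, we obtain an orthogonal matrix $R$ with
\[
\Pi E_*\Pi=qRE_*R^\top,\qquad E_*u=Ru .
\]

\noindent\emph{Step 3: a true run.}
For a pair $w=(E,v)$ with $E$ symmetric, define
\[
\mathcal M(\sigma,w)=(q^{-1}R^\top\Pi'E\Pi'R,\ R^\top Ev),
\]
where $\Pi'$ projects onto $((I-\sigma E)v)^\perp$. This map is smooth near $(0,w_*)$, where $w_*=(E_*,u)$, and $\mathcal M(0,w_*)=w_*$. We solve $w_{t+1}=\mathcal M(\sigma q^t,w_t)$ by the Lyapunov--Perron method.

Let $\mathcal A=\partial_w\mathcal M(0,w_*)$, and choose $\theta\in(q,1)$ that is not the modulus of an eigenvalue of $\mathcal A$. On the Banach space of sequences with $\sup_{t\ge0}\theta^{-t}\|e_t\|<\infty$, the map
\[
(\sigma,e)\mapsto\big(w_*+e_{t+1}-\mathcal M(\sigma q^t,w_*+e_t)\big)_{t\ge0}
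\]
is $C^1$ near the origin and vanishes there. Its derivative in $e$ is $(e_{t+1}-\mathcal Ae_t)_t$. This operator has a bounded right inverse: solve forward from $t=0$ on the spectral subspace of moduli below $\theta$, and backward from infinity on the complementary one. The implicit function theorem gives, for small $\sigma>0$, a solution $w_t=(E_t,v_t)\to w_*$ that is uniformly close to $w_*$.

Then
\[
H_t=I-\sigma q^tR^tE_tR^{-t},\qquad x_t=\sigma^tq^{t(t-1)/2}R^tv_t
\]
satisfy \eqref{eq:quad}. For small $\sigma$, every $H_t$ is close to $I$, so every unit step satisfies \eqref{eq:wolfe}. The matrix $E_1$ is singular and close to $E_*$, hence positive semidefinite. Thus $I\preceq B_1\preceq\kappa I$ for small $\sigma$. Start the run at time $1$. Then $t^{-2}\log\Delta_t\to\log q\ge-\log(9/4)/n$. \qed

\subsection{Proof of Theorem~\ref{thm:delay}}

Fix $b\ge\max\{6,1+\beta^{-2}\}$ with $b>1/(1-\beta)$. We build a run on $\frac12\|x\|^2$ backward in time. A \emph{state} consists of a subspace $V$, a nonzero $x\in V$, and a matrix $B\succeq I$ that is the identity on $V^\perp$ and satisfies
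\begin{equation}\label{eq:state}
x^\top B^{-1}x=b\|B^{-1}x\|^2 .
\end{equation}

\noindent\emph{A backward step.}
Suppose $u\in V$ is a unit vector with $Bu=u$, and that the restriction $G$ of $B$ to $V\cap u^\perp$ satisfies $G\succeq2I$. Write $x=au+w$ with $w\perp u$, choosing the sign of $u$ so that $a\ge0$. By \eqref{eq:state}, $(b-1)a^2\le w^\top G^{-1}w$, and in particular $w\ne0$. For $p>0$ with $p^2\ge w^\top G^{-1}w$, put
\[
x^-=pu+w,\qquad B^-=B-uu^\top+\frac b{p^2}\,x^-(x^-)^\top .
\]
Then $B^-\succ0$ and $(B^-)^{-1}x^-=(p/b)u$, so \eqref{eq:state} persists. The move from $x^-$ to $x$ is a BFGS step, and it updates $B^-$ to $B$. It satisfies \eqref{eq:wolfe} because $0\le a/p\le(b-1)^{-1/2}\le\beta$. The unit step violates the curvature condition, because $1-1/b>\beta$.

For $0<\theta<\min\{b,\lambda_{\min}(G)\}$, a Schur complement shows that
\begin{equation}\label{eq:schur}
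B^-|_V\succeq\theta I\iff p^2\ge\frac{b\theta}{b-\theta}\,w^\top(G-\theta)^{-1}w,
\end{equation}
and equality on the right makes $\theta$ an eigenvalue. Let $\Lambda=\|x\|^2/x^\top B^{-1}x\ge1$. After the backward step, $\Lambda^-=b(1+\|w\|^2/p^2)$ and $\Tr B^-=\Tr B-1+\Lambda^-$. We use two choices of $p$.
\begin{itemize}
\item \emph{Tight step.} Take equality in \eqref{eq:schur} with $\theta=1$. Then $B^-|_V$ has the eigenvalue $1$. Its other eigenvalues are at least $\lambda_{\min}(G)$, since $B^-|_V\succeq0\oplus G$. So another backward step is possible. Also $x^\top B^{-1}x=a^2+w^\top G^{-1}w\le p^2\le2\|w\|^2$. Hence $\Lambda^-\le2b\Lambda$ and $\|x^-\|^2\le3\|x\|^2$.
\item \emph{Loose step.} Take $p^2=6d\|w\|^2$. If $\lambda_{\min}(G)\ge\theta+1/d$ with $2\le\theta\le3$, then $B^-|_V\succeq\theta I$ by \eqref{eq:schur}. Also $\Lambda^-\le2b$ and $\|x^-\|^2\le7d\|x\|^2$.
\end{itemize}

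\noindent\emph{The run.}
Start with $V=\R e_1$, $x=e_1$ and $B|_V=b$. In one cycle, enlarge $V$ by a unit vector $u\perp V$, and then make $m-1$ tight steps and one loose step. After $j$ cycles, $B|_V\succeq(3-j/d)I$. So we can perform $d-1$ cycles, with $T=(d-1)m$ steps in total, and $\Lambda\le(2b)^m$ throughout. Read forward, this is a run with $B_0\succeq I$ and
\[
\Tr B_0\le d+b+T(2b)^m\le d(4b)^m,\qquad \Delta_T/\Delta_0\ge3^{-T}(7d)^{-d}.
\]
Take $m=\lfloor\log(\kappa/d)/\log(4b)\rfloor$, so that $B_0\preceq\kappa I$. For $\kappa\ge(4b)^2d^2$, we have $m\asymp\log\kappa\gtrsim\log(7d)$. Hence $T\asymp d\log\kappa$ and $\Delta_T\ge e^{-O(T)}\Delta_0$. \qed

\subsection{Proof of Theorem~\ref{thm:global}}

We prescribe points, gradients and values, and then interpolate them. This strategy, with rotationally symmetric orbits, is familiar from the nonconvex examples of Mascarenhas \cite{Mas04} and Dai \cite{Dai13}. For data $(x_t,g_t,f_t)$, write $D(j,t)=f_j-f_t-g_t^\top(x_j-x_t)$. The following lemma is a smoothed form of convex interpolation \cite{THG17}.

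\begin{lemma}\label{lem:interp}
Let $0<\mu'\le L'/2$. Suppose finitely many triples, with pairwise distances $\|x_j-x_t\|\ge r>0$, satisfy
\begin{equation}\label{eq:interp}
D(j,t)\ge\frac4{L'}\|g_j-g_t\|^2+4\mu'\|x_j-x_t\|^2\qquad\text{for all }j,t .
\end{equation}
Then some $f$ with $f(x_t)=f_t$ and $\nabla f(x_t)=g_t$ satisfies Assumption~\ref{ass} with constants $\mu'$, $L'$ and $M=(d+1)L'\sqrt{L'/\mu'}/r$.
\end{lemma}

\begin{proof}
Subtract $\frac{\mu'}2\|x\|^2$ from the data, and mark the new data by a hat. Then
\[
\hat D(t,j)\ge\tfrac2{L'}\|\hat g_j-\hat g_t\|^2+\mu'\|x_j-x_t\|^2 .
\]
Maximizing over probability vectors $\pi$, define
\[
\psi(x)=\max_\pi\Big\{\sum_t\pi_t\Big(\hat f_t+\hat g_t^\top(x-x_t)+\frac{\|\hat g_t\|^2}{L'}\Big)-\frac1{L'}\Big\|\sum_t\pi_t\hat g_t\Big\|^2\Big\}.
\]
This is the conjugate of a $(2/L')$-strongly convex function, so it is convex and $(L'/2)$-smooth. The vertex $t$ is a maximizer exactly when, for all $j$,
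\[
\hat D(t,j)\ge\tfrac1{L'}\|\hat g_j-\hat g_t\|^2+(\hat g_j-\hat g_t)^\top(x-x_t).
\]
By the AM-GM inequality, this holds for $\|x-x_t\|\le r':=r\sqrt{\mu'/L'}$. On that ball, $\psi(x)=\hat f_t+\hat g_t^\top(x-x_t)$. Convolve $\psi$ with the probability density proportional to $(1-\|x\|/r')_+$, and add back $\frac{\mu'}2\|x\|^2$. The convolution preserves the data at each $x_t$. The gradient of the density has $L^1$ norm $(d+1)/r'$, which gives the bound on $M$.
\end{proof}

\noindent\emph{Step 1: a slow spiral.}
Let $N\ge60$ be large, and put $\nu=5/N$, $\varrho=1-\nu$ and $\vartheta=1-\nu/2$. Then $e^{-6}\le\varrho^N\le1/100$. For $1\le l\le N$, let
\[
\omega_l=\frac{(2l-1)\pi}N,\qquad \gamma_l=\frac1{N\sin(\omega_l/2)},\qquad \Gamma=\sum_l\gamma_l\asymp\log N .
\]
Identify $\mathbb C^N$ with $\R^{2N}$, with the real inner product. For $a\in\mathbb Z$, define
\[
n_a=\big(\sqrt{\gamma_l}\,e^{\im\omega_l(a+1/2)}\big)_l,\qquad m_a=\big(-\im\vartheta\sqrt{\gamma_l}\,e^{\im\omega_la}\big)_l,\qquad W=\operatorname{diag}\big(\sin(\omega_l/2)\big).
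\]
Then $\|n_a\|,\|m_a\|\le\sqrt\Gamma$, $m_{a+1}-m_a=2\vartheta Wn_a$ and $n_0^\top m_0=-\vartheta$. The product $n_0^\top Wn_a=\frac1N\sum_l\cos(\omega_la)$ equals $(-1)^{a/N}$ if $N$ divides $a$, and is zero otherwise. Hence $|n_0^\top m_a|=\vartheta$ for all $a$, and
\begin{equation}\label{eq:sign}
n_0^\top m_a=\vartheta\quad(1\le a\le N),\qquad n_0^\top m_a=-\vartheta\quad(-N<a\le0).
\end{equation}
In $\R\times\R^{2N}$, let $p=(1,0)$, and define for $a\in\mathbb Z$
\[
\begin{aligned}
s_{3a}&=-\varrho^a(1,m_a), & h_{3a}&=0,\\
s_{3a+1}&=-\varrho^a(1,m_a+Wn_a),\qquad & h_{3a+1}&=\varrho^a(0,n_a),\\
s_{3a+2}&=-\varrho^a(0,Wn_a), & h_{3a+2}&=\varrho^a(-\vartheta,n_a).
\end{aligned}
\]
For $t=3a+i$ with $i\in\{0,1,2\}$, put $\lambda_t=\varrho^a$, $e_t=i\lambda_t^2/3$, and
\[
x_t=-\sum_{k\ge t}s_k,\qquad \chi_t=p^\top x_t=\lambda_t(2/\nu-i),\qquad
g_t=\tfrac\nu2\chi_tp+h_t,\qquad f_t=\tfrac\nu4\chi_t^2+e_t .
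\]
Include the index $\infty$, at which all these quantities are zero. The shift $t\mapsto t+3$ acts as a rotation followed by scaling by $\varrho$.

We check that these data follow BFGS with unit steps and $H_{3a}=(1,m_a)(1,m_a)^\top+(0\oplus W)$. By symmetry it suffices to treat $a=0$. With $q=(\vartheta,n_0)$, the gradients $g_0,g_1,g_2,g_3$ are $p,\ q,\ q-p,\ \varrho p$. We have $H_0p=(1,m_0)$ and $H_0q=(0,Wn_0)$, so $p$ and $q$ are $H_0$-orthonormal. Thus $B_0=B'+pp^\top+qq^\top$, where $B'$ annihilates $H_0p$ and $H_0q$. The three steps are $-H_0p$, $-H_0(p+q)$ and $-H_0q$. Direct substitution gives, for $t=0,1,2$,
\[
B_ts_t=-g_t,\qquad g_t^\top s_t=-1,\qquad g_{t+1}^\top s_t=0,
\]
where the successive updates are
\[
\begin{aligned}
B_1&=B'+qq^\top+(q-p)(q-p)^\top,\\
B_2&=B'+(q-p)(q-p)^\top+pp^\top,\\
B_3&=B'+pp^\top+(q-2\vartheta p)(q-2\vartheta p)^\top .
\end{aligned}
\]
The last formula says that $H_3=UH_0U^\top$ with $U=I+2\vartheta H_0qp^\top$. This $U$ maps $(1,m_0)$ to $(1,m_1)$ and fixes $0\times\R^{2N}$, so $H_3$ has the stated form. Each of the three steps decreases $f_t$ by at least $2/3-3\nu/4>1/2$. Hence \eqref{eq:wolfe} holds.

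\medskip\noindent\emph{Step 2: the spiral satisfies \eqref{eq:interp}.}
For $j\ne t$, let $\bar\lambda=\max\{\lambda_j,\lambda_t\}$. Let $\iota=0$ if $h_j=h_t=0$, and $\iota=1$ otherwise. We claim that
\begin{equation}\label{eq:slack}
D(j,t)\gtrsim\nu(\chi_j-\chi_t)^2+\iota\bar\lambda^2 .
\end{equation}
We have
\[
D(j,t)=\tfrac\nu4(\chi_j-\chi_t)^2+E,\qquad E=e_j-e_t-h_t^\top(x_j-x_t).
\]
The claim is immediate for $t=\infty$. By symmetry we may therefore take $t\in\{0,1,2\}$.

First suppose $|\lfloor j/3\rfloor|<N$, so that $\lambda_j\asymp1$. If $t=0$, then $E=e_j$, which suffices. For $t=1,2$, \eqref{eq:sign} gives the following values when $|\lfloor k/3\rfloor|<N$:
\[
\begin{array}{c|ccccc}
 & k<0 & k=0 & k=1 & k=2 & k\ge3\\ \hline
h_1^\top s_k & \ge0 & \vartheta & -\nu/2 & -1 & \le0\\
h_2^\top s_k & \ge0 & 2\vartheta & \varrho & -1 & 0
\end{array}
\]
Summing over the steps between $t$ and $j$ gives $E\ge1/4$ in both cases. So \eqref{eq:slack} holds.

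Now suppose $|\lfloor j/3\rfloor|\ge N$ or $j=\infty$. For every $k$ we have $|h_t^\top s_k|\le3\lambda_k$. For $j>t$, this bound and the table give $E\ge-9\varrho^N/\nu$. For $j<t$, the bound gives $E\ge-10\lambda_j/\nu$. In both cases $E\ge-0.1\bar\lambda^2/\nu$, whereas
\[
\tfrac\nu4(\chi_j-\chi_t)^2\ge(\varrho-0.01)^2\bar\lambda^2/\nu\ge0.8\bar\lambda^2/\nu .
\]
This completes the proof of \eqref{eq:slack}.

The definitions also give
\[
\|x_j-x_t\|\lesssim\sqrt\Gamma\,(|\chi_j-\chi_t|+\iota\bar\lambda),\qquad
\|g_j-g_t\|\lesssim\nu|\chi_j-\chi_t|+\iota\sqrt\Gamma\,\bar\lambda .
\]
So \eqref{eq:interp} holds with $L'\asymp\Gamma$ and $\mu'\asymp\nu/\Gamma$. We may assume $L'\ge30$ and $\mu'(\Gamma+3)\le1/100$.

\medskip\noindent\emph{Step 3: reaching the spiral from $LI$.}
Keep the indices $t\ge0$ and $\infty$. Add one coordinate direction $e$, in which the spiral is zero and its matrices equal $1$. Thus $d=2N+2$. We now prepend finitely many points.

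Let $(x,g,B)$ be the current first state, and $H=B^{-1}$. For $\eta>0$ and a vector $g^-$ much longer than $g$, put $y=g-g^-$, $s=Hy$, $\xi=(g^-)^\top Hg^-$, and
\[
x^-=x-s,\qquad f^-=\frac\xi2,\qquad B^-=B-\frac{yy^\top}{y^\top s}+\eta\,\frac{g^-(g^-)^\top}{-(g^-)^\top s}.
\]
Then $B^-s=-\eta g^-$, and a BFGS step of size $\eta$ leads from the new state to the old one. We use this construction only when
\begin{equation}\label{eq:adm}
\|H\|\le\Gamma+3\qquad\text{and}\qquad \xi\ge\|g^-\|^2/3 .
\end{equation}
Let $\sigma$ be the supremum of $(\|x_j\|+\|g_j\|+\sqrt{f_j})/\|g^-\|$ over the points already present. As $\sigma\to0$, uniformly for fixed $N$, we have
\[
x^-=Hg^-+o(\sqrt\xi),\qquad -(g^-)^\top s=\xi+o(\xi),\qquad g^\top s=o(\xi).
\]
Both values of $D$ between the new point and any old point are then $\xi/2+o(\xi)$. The right side of \eqref{eq:interp} is at most $0.44\,\xi+o(\xi)$. So \eqref{eq:interp} and \eqref{eq:wolfe} hold once $\sigma$ is below a threshold that depends only on $N,\alpha,\beta$. We use two moves.
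\begin{itemize}
\item[(J)] Take for $g^-$ a very large multiple of a chosen vector $v$. Then $B^-$ is arbitrarily close to $B+(\eta-1)vv^\top/v^\top Hv$.
\item[(R)] Directly after (J), take $\eta=1$ and $g^-=g/\theta$, where $|\theta|>0$ is small. Then $\sigma=O_N(|\theta|)$ and $B^-=B+\frac\theta{1-\theta}\,gg^\top/g^\top Hg$.
\end{itemize}
Thus (J) with $\eta=1$, followed by (R), adds any sufficiently small real multiple of $vv^\top$ to $B$, with an arbitrarily small error. For a unit vector $w\perp e$,
\[
ww^\top=\tfrac12(e+w)(e+w)^\top+\tfrac12(e-w)(e-w)^\top-ee^\top .
\]
Let $B^*$ be the first matrix of the spiral. Using the spectral decomposition of $I-B^*$ and the vectors $v\in\{e,e\pm w\}$, we can follow the segment from $B^*$ to $I$ as closely as we wish in finitely many moves. Every matrix on this segment fixes $e$ and has an inverse of norm at most $\Gamma+2$. So \eqref{eq:adm} holds throughout.

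Finally, put $L=2L'/(1-\beta)$, and apply (J) with $\eta=L$ once along each coordinate axis. The first matrix is now arbitrarily close to $LI$. In these $d$ steps the search direction $d_t$ satisfies $-g_t^\top d_t=(1+o(1))L\|d_t\|^2$. Any $L'$-smooth interpolant therefore has
\[
\nabla f(x_t+d_t)^\top d_t\le g_t^\top d_t+L'\|d_t\|^2<\beta g_t^\top d_t ,
\]
so the unit step is rejected, as required. All the other steps are unit steps.

\medskip\noindent\emph{Step 4: conclusion.}
The prefix from Step 3 does not depend on $T$. Apply Lemma~\ref{lem:interp} to this prefix and the spiral indices $0,\dots,T,\infty$. The resulting function has minimizer $0$ and minimum value $0$. Distinct spiral points among these are at least $\lambda_T/\sqrt\Gamma$ apart. Thus
\[
\log(\Delta_0/\Delta_T)\le O(T/N)+O_N(1),\qquad \log(1+C_0)\le O(T/N)+O_N(1).
\]
A change of variables close to the identity makes the initial matrix exactly $LI$. The function remains $L$-smooth and $(\mu'/2)$-strongly convex, and $L/\mu'\asymp N\log^2N$. Given a large $\kappa$, choose $N\asymp\kappa/\log^2\kappa$ with $2L/\mu'\le\kappa$ and $d\le\kappa/\log^2\kappa$, and take $\mu=L/\kappa$. For large $T$, the terms $O_N(1)$ are absorbed. \qed

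\end{document}
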